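\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}[pro]{Theorem}
\newtheorem{lema}[pro]{Lemma}
\numberwithin{equation}{section}
\newcommand{\w}{\wedge}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\li}{\mathcal{L}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\di}{\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Deformations of nearly $G_2$ structures beyond second order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the moduli space of nearly $G_2$ structures on a compact manifold is locally modelled on the critical set of one real analytic function, whose cubic term is the obstruction found by Nagy and Semmelmann. Further obstructions do occur, even when there is only one Killing spinor, and structures with one Killing spinor need not be rigid. We also prove that small Einstein deformations of squashed $3$-Sasaki metrics are nearly $G_2$, and we construct proper nearly $G_2$ structures on infinitely many Eschenburg spaces.
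\end{abstract}
\maketitle

\section{Introduction}
Let $M^7$ be a compact connected manifold and $\varphi$ a $G_2$ structure on it, with metric $g$ and dual form $\psi=\star\varphi$. The structure is nearly $G_2$ if, after scaling,
\begin{equation}\label{str}
\di\varphi=4\psi .
\end{equation}
Then $\Ric=6g$ and $\varphi$ corresponds to a Killing spinor. As in \cite{NS1} we call $\varphi$ \emph{proper} if the space of Killing spinors is one-dimensional, or equivalently if all Killing fields preserve $\varphi$. For simply connected $M$ this means that the metric cone has holonomy $\mathrm{Spin}(7)$. Examples of this kind are
\begin{itemize}
\item[$\bullet$] the homogeneous ones, among them the Aloff-Wallach spaces \cite{FKMS}
\item[$\bullet$] the squashed $3$-Sasaki manifolds \cite{FKMS,GS}
\item[$\bullet$] a recent inhomogeneous structure on the Berger space \cite{SS}, and those announced in \cite{Zh}, which arise by gluing.
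\end{itemize}

The essential infinitesimal deformations of $\varphi$ form the finite dimensional space
$$\F=\{\alpha\in\Omega^4_{27}:\di\star\alpha=-4\alpha\},$$
see \cite{AS}. We say that $\alpha\in\F$ is \emph{unobstructed to order $m$} if there is a smooth curve of $G_2$ structures with $\varphi_0=\varphi$, $\dot\psi_0=\alpha$ and $\di\varphi_t-4\psi_t=O(t^{m+1})$. We call $\alpha$ \emph{integrable} if the curve can be chosen to solve \eqref{str}. Nagy and Semmelmann \cite{NS1} introduced the quadratic map
$$\K:\F\to\F^*,\qquad \K(\alpha)\gamma=\int_MQ(\alpha)\w\gamma,$$
where $Q$ is the second derivative of Hitchin's duality map. They proved that for proper $\varphi$ the elements unobstructed to second order are the zeros of $\K$. They also showed that $\K^{-1}(0)=\{0\}$ for the squashed Aloff-Wallach space $N(1,1)$; see \cite{DS} for related results. Our first theorem treats all orders at once and does not assume properness. We leave aside the round sphere, which is rigid.

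\begin{teo}\label{main}
Let $(M,\varphi)$ be a compact nearly $G_2$ manifold other than the round sphere. On a ball around $0\in\F$ there are an $\Aut(M,\varphi)$-invariant real analytic function $w$ and an equivariant smooth family of $G_2$ structures $\varphi_x$, with $\varphi_0=\varphi$, such that the following hold.
\begin{itemize}
\item[(i)] $\varphi_x$ solves \eqref{str} if and only if $\di w(x)=0$. Every solution $C^\infty$-close to $\varphi$ is isomorphic to such a $\varphi_x$. Two of these are isomorphic exactly when their parameters lie in one $\Aut(M,\varphi)$-orbit.
\item[(ii)] $\alpha\in\F$ is unobstructed to order $m$ if and only if $\di w(x_t)=O(t^{m+1})$ for some smooth curve $x_t=t\alpha+O(t^2)$.
\item[(iii)] $\di w(x)=\frac12\K(x)+O(|x|^3)$. Hence $\alpha$ is unobstructed to second order if and only if $\K(\alpha)=0$, and $\varphi$ is rigid when $\K^{-1}(0)=\{0\}$.
\item[(iv)] There is an integer $m_0=m_0(M,\varphi)$ such that every $\alpha\in\F$ unobstructed to order $m_0$ is integrable.
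\end{itemize}
\end{teo}

One would like to know whether $m_0=2$ always suffices, and whether proper structures are always rigid. The answer to both questions is negative.

\begin{teo}\label{examples}
\begin{itemize}
\item[(i)] There is a compact proper nearly $G_2$ manifold with an element of $\K^{-1}(0)$ which is obstructed to third order.
\item[(ii)] There is a compact manifold carrying a $45$-dimensional family of proper nearly $G_2$ structures, in which each isomorphism class occurs only finitely often.
\end{itemize}
\end{teo}

Both follow from Theorem \ref{fano}, which computes the quartic term of $w$ along the deformations of a K\"ahler-Einstein Fano threefold and decides which of them are integrable. The examples are proper in the sense of \cite{NS1}, but they are finite quotients of Sasaki-Einstein manifolds. We do not know whether either phenomenon occurs when the cone has holonomy $\mathrm{Spin}(7)$.

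The next two theorems do apply to that case. Recall from \cite{AS} that $\F$ embeds in the space of essential infinitesimal Einstein deformations of $g$.

\begin{teo}\label{einstein}
Let $\varphi$ be proper and assume that every essential infinitesimal Einstein deformation of $g$ comes from $\F$. Then every Einstein metric $C^\infty$-close to $g$ is, up to scale, induced by a nearly $G_2$ structure close to $\varphi$. This applies to all squashed $3$-Sasaki manifolds. In particular the squashed metric on $N(1,1)$ is rigid as an Einstein metric.
\end{teo}

The last two assertions solve the problems posed in \cite[Remark 1.2]{NS2}.

Finally, the obstruction which makes $N(1,1)$ rigid can be used to produce new examples. Let $\mathfrak t=\{k\in\R^3:\sum k_i=0\}$. A rational vector $\zeta=(k,l)\in\mathfrak t\oplus\mathfrak t$ generates a circle acting on $\mathrm{SU}(3)$ by $p\mapsto \mathrm{diag}(e^{isk})\,p\,\mathrm{diag}(e^{-isl})$. If the action is free, up to its kernel, the quotient is the simply connected Eschenburg space $E_\zeta$ of \cite{Es}. The vector $\zeta_0=(0,(1,1,-2))$ gives $N(1,1)$.

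\begin{teo}\label{esch}
Every Eschenburg space $E_\zeta$ with $\zeta$ sufficiently close to $\zeta_0$ carries a nearly $G_2$ structure whose cone has holonomy $\mathrm{Spin}(7)$. If the $k_i$ are distinct and $l_1\ne l_2$, its algebra of Killing fields is abelian of dimension $3$, so it is neither homogeneous nor a squashed $3$-Sasaki structure. This occurs for infinitely many homotopy types.
\end{teo}

Theorem \ref{main} is an analogue of Koiso's description of Einstein moduli spaces \cite{Ko}. Its proof uses Hitchin's functional \cite{Hi} and a splitting of exact $4$-forms of the kind found in \cite{Fo,DS}; the second variation of this functional is also studied in \cite{So}. Deformations of Sasaki-Einstein metrics were related to Killing spinors in \cite{Co}, and quotients with a single parallel spinor are described in \cite{MS}. The existence part of Theorem \ref{fano} follows the moment map method of \cite{Sz,Bro}. For third order Einstein deformations of K\"ahler-Einstein metrics see \cite{Na,Kr}. Perturbing an isometric flow inside a torus is an idea from foliation theory \cite{HS}, and nearly K\"ahler structures on weighted projective spaces with nearly equal weights are announced in \cite{Zh}.

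\section{Preliminaries}
\subsection{Linear algebra}
Our orientation convention is $(X\lrcorner\varphi)^2\w\varphi=6|X|^2\vol$; that of \cite{NS1} is obtained by changing the sign of $\varphi$. Vectors and $1$-forms are identified by the metric. For $k=3,4$ we have $\Lambda^k=\Lambda^k_1\oplus\Lambda^k_7\oplus\Lambda^k_{27}$, and $\Lambda^3_a\w\Lambda^4_b=0$ for $a\neq b$. Moreover $|X\w\varphi|^2=4|X|^2$, and $\star(X\w\gamma)=-X\lrcorner\star\gamma$ for $\gamma\in\Lambda^3$.

Once the orientation is fixed, a $4$-form $\psi'$ near $\psi$ determines a $G_2$ form $\varphi(\psi')$ and a volume form $\vol(\psi')$, both depending analytically on $\psi'$. By \cite{Hi} the derivative of $\vol$ at $\psi'$ is $\alpha\mapsto\frac14\varphi(\psi')\w\alpha$, and
\begin{equation}\label{hat}
\varphi(\psi+\alpha)=\varphi+\widehat\alpha+N(\alpha),\qquad \widehat\alpha=\star\big(\tfrac34\alpha_1+\alpha_7-\alpha_{27}\big),
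\end{equation}
where $N(\alpha)=\frac12Q(\alpha)+O(|\alpha|^3)$. In \cite{NS1} the volume form is kept fixed. For $\alpha\in\Lambda^4_{27}$ this changes $Q(\alpha)$ by a multiple of $\varphi$, so our $\K$ agrees up to sign with the map defined there.

\subsection{Hitchin's functional}
Let $\E$ be the space of exact $4$-forms, and let $\di^{-1}=\di^\star\Delta^{-1}$ on $4$-forms. For $\psi'=\di\beta'$ near $\psi$ put
$$W(\psi')=4\int_M\vol(\psi')-2\int_M\beta'\w\psi'.$$
This does not depend on the choice of $\beta'$ and is invariant under orientation preserving diffeomorphisms. For $\chi\in\E$ we have
\begin{equation}\label{dW}
\di W_{\psi'}(\chi)=\int_M(\varphi(\psi')-4\beta')\w\chi ,
\end{equation}
so the critical points of $W$ are the solutions of \eqref{str}. The Hessian at $\psi$ is the symmetric form
$$H(\chi,\chi')=\int_M(\widehat\chi-4\di^{-1}\chi)\w\chi',$$
and
\begin{equation}\label{dWu}
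\di W_{\psi+u}(\chi)=H(u,\chi)+\int_MN(u)\w\chi .
\end{equation}
We write $\equiv$ for equality of $3$-forms modulo closed forms and $(\cdot,\cdot)$ for the $L^2$-product. An \emph{operator of order $0$} is a classical pseudodifferential operator of that order.

\section{Deformation theory}
\subsection{Structure of the Hessian}
Consider the subspaces
$$O=\{\li_Y\psi=\di(Y\lrcorner\psi)\},\qquad B=\{\di(f\varphi)\},\qquad C=\E\cap\Omega^4_{27}$$
of $\E$, and let $\mathfrak a=\{Y:\li_Y\psi=0\}$. Put $S=B\oplus C$ and $S'=B\oplus(C\cap\F^\perp)$.

\begin{pro}\label{split}
We have $\E=O\oplus B\oplus C$, with projections of order $0$, and $Y\mapsto\li_Y\psi$ has an inverse $O\to\mathfrak a^\perp$ of order $-1$. The kernel of $H$ is $O\oplus\F$. There is an operator $G:\Omega^3\to S'$ of order $0$ uniquely determined by
$$H(G\beta,\chi)=\int_M\beta\w\chi\qquad\text{for all }\chi\in S'.$$
\end{pro}
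\begin{proof}
Invariance of $W$ gives $H(O,\cdot)=0$. For $\chi=\di(f\varphi)=\di f\w\varphi+4f\psi$, formula \eqref{hat} yields $\widehat\chi-4f\varphi=-\nabla f\lrcorner\psi-f\varphi$. Hence $H(B,C)=0$ and
\begin{equation}\label{HB}
H(\di(f\varphi),\di(f'\varphi))=4\int_M(\Delta f-7f)f'\vol .
\end{equation}
By the Lichnerowicz-Obata theorem $\Delta-7$ is invertible. So $H$ is non-degenerate on $B$, and $O\cap B=0$.

For $\chi\in C$ we have $0=H(\li_Y\psi,\chi)=-(\li_Y\psi,\chi)$, by type considerations. Thus $C$ is $L^2$-orthogonal to $O$. It is orthogonal to $B$ by type.

Now let $\Lambda=\pi_{1\oplus7}\star\di$, acting on $\Omega^3_{1\oplus7}$. This operator is formally self-adjoint. It is also elliptic. Indeed, suppose $X\w(f\varphi+Y\lrcorner\psi)\in\Lambda^4_{27}$ with $X\neq0$. Then $\la X,Y\ra=0$ and $fX+c\,X\times Y=0$ for a universal constant $c\ne0$, so $f$ and $Y$ vanish.

If $\gamma\in\ker\Lambda$ then $\di\gamma\in C\cap(O\oplus B)=0$, hence $\ker\Lambda=\mathfrak a\lrcorner\psi$. As these forms are closed, $\pi_{1\oplus7}\star\chi$ is orthogonal to $\ker\Lambda$ for all $\chi\in\E$. Therefore $\chi-\di\Lambda^{-1}\pi_{1\oplus7}\star\chi\in C$. This proves the first sentence of the claim, and shows that the orthogonal projection $q$ of $\Omega^4$ onto $C$ has order $0$.

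On $C$ we have $H(\chi,\chi')=-(A\chi,\chi')$, where $A=1+4q\star\di^{-1}q$ is self-adjoint and elliptic of order $0$. A form $\chi\in C$ lies in $\ker A$ if and only if $H(\chi,\E)=0$. This means $\di\widehat\chi=4\chi$, that is $\chi\in\F$. Finally we may take
$$G\beta=\di(f\varphi)-A^{-1}q'\star\beta,\qquad 4(\Delta-7)f=\star(\di\beta\w\varphi),$$
where $q'$ is the orthogonal projection onto $C\cap\F^\perp$.
\end{proof}

\subsection{The reduced equation}\label{red}
Fix $k\ge6$ and complete all spaces in the Sobolev norm $H^k$. The map $N$ is analytic near $0$ in $H^k$. By \eqref{dWu}, for small $u\in S$ the form $\di W_{\psi+u}$ vanishes on $S'$ if and only if
\begin{equation}\label{fix}
u=x-GN(u)
\end{equation}
for some $x\in\F$. By the analytic implicit function theorem, \eqref{fix} has a unique small solution $u(x)=x+O(|x|^2)$. It is analytic and equivariant in $x$.

\begin{lema}\label{reg}
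The map $x\mapsto u(x)$ is smooth with values in every $H^l$.
\end{lema}
\begin{proof}
Let $\Phi_s$, $s\in\R^n$, be the composition of the flows of $n$ vector fields which span every tangent space. Then $\Phi_s^*u$ solves the equation obtained from \eqref{fix} by conjugating with $\Phi_s^*$. The conjugates of an operator of order $0$ depend smoothly on $s$ in the operator norm of $H^k$. The conjugates of the fibrewise map $N$ also depend smoothly on $s$. By uniqueness and smooth dependence in the implicit function theorem, $(s,x)\mapsto\Phi_s^*u(x)$ is smooth into $H^k$. Differentiating in $s$ proves the claim.
\end{proof}

We define
$$\psi_x=\psi+u(x),\qquad\varphi_x=\varphi(\psi_x),\qquad w(x)=W(\psi_x)-W(\psi).$$
Since $u(x)-x\in S'$, equation \eqref{dWu} gives
\begin{equation}\label{dw}
\di w(x)\gamma=\di W_{\psi_x}(\gamma)=\int_MN(u(x))\w\gamma\qquad\text{for }\gamma\in\F .
\end{equation}

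\begin{lema}\label{slice}
\begin{itemize}
\item[(i)] For small $u\in S$, every exact form of class $H^{k-1}$ can be written as $\chi+\li_Y(\psi+u)$ with $\chi\in S$ of class $H^{k-1}$ and $Y$ of class $H^k$, with uniform bounds.
\item[(ii)] For $\psi'\in\E$ close to $\psi$ in $H^{k+1}$ there is a unique small $Y\in\mathfrak a^\perp$ of class $H^{k+1}$ with $\exp(Y)^*\psi'\in\psi+S$. Along a smooth curve of smooth forms $\psi'$, both $Y$ and $\exp(Y)^*\psi'$ vary smoothly.
\end{itemize}
\end{lema}
\begin{proof}
The map $(\chi,Y)\mapsto\chi+\di(Y\lrcorner(\psi+u))$, with $Y\in\mathfrak a^\perp$, is an isomorphism for $u=0$ by Proposition \ref{split}. So it is one for small $u$, which proves (i).

The map $(Y,\psi')\mapsto\exp(Y)^*\psi'$ is $C^1$ from $H^{k+1}\times H^{k+1}$ to $H^k$, and is smooth along smooth families of smooth forms; see \cite{Eb}. Part (ii) follows by applying the implicit function theorem to the $O$-component of $\exp(Y)^*\psi'-\psi$.
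\end{proof}

\section{Proof of Theorem \ref{main}}
(i) The form $\di W_{\psi_x}$ vanishes on $S'$ by construction and on all $\li_Y\psi_x$ by invariance. On $\F$ it equals $\di w(x)$. By Lemma \ref{slice}(i) it vanishes if and only if $\di w(x)=0$.

A solution close to $\varphi$ can be moved into $\psi+S$ by Lemma \ref{slice}(ii). There it solves \eqref{fix}, so it is some $\psi_x$. The diffeomorphism used is an isometry between smooth metrics, hence smooth.

Now suppose $F_n^*\varphi_{x_n}=\varphi_{y_n}$ with $x_n,y_n\to0$. The $F_n$ are isometries between metrics converging to $g$, so a subsequence converges smoothly to an element of $\Aut(M,\varphi)$. We can then write $F_n=a_n\circ\exp(Y_n)$ with $a_n\in\Aut(M,\varphi)$ and $Y_n\to0$ in $\mathfrak a^\perp$. Both $a_n^*\psi_{x_n}$ and $\psi_{y_n}$ lie in $\psi+S$. By uniqueness in Lemma \ref{slice}(ii) we get $Y_n=0$, so $y_n=a_n^*x_n$. This proves (i) on a sufficiently small ball.

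\medskip
(ii) Let $\varphi_t$ be tangent to $\alpha$ and solve \eqref{str} to order $m$. After replacing $\psi_t$ by $\frac14\di\varphi_t$ we may assume that $\psi_t$ is exact, with $\di W_{\psi_t}=O(t^{m+1})$. Lemma \ref{slice}(ii) moves this curve to a curve $\psi+u_t$ in $\psi+S$ with the same property. Its tangent is unchanged, because $\alpha\in S$. Let $x_t$ be the $\F$-component of $u_t$. Then $u_t$ solves \eqref{fix} up to $O(t^{m+1})$, so $u_t=u(x_t)+O(t^{m+1})$. By \eqref{dw} we get $\di w(x_t)=O(t^{m+1})$.

Conversely, if $\di w(x_t)=O(t^{m+1})$ then $\di W_{\psi_{x_t}}=O(t^{m+1})$ by Lemma \ref{slice}(i). So $\varphi_{x_t}$ solves \eqref{str} to order $m$.

\medskip
(iii) The expansion follows from \eqref{dw}, and the second order criterion from (ii). If $\K^{-1}(0)=\{0\}$ then $|\di w(x)|\ge c|x|^2$ near $0$ with $c>0$, so $0$ is an isolated critical point.

\medskip
(iv) The approximation theorems of Pfister-Popescu \cite{PP} and Artin \cite{Ar} combine to the following statement. For a finite system of convergent real power series there is an $m_0$ such that every solution $x_t\in t\R[[t]]^n$ modulo $t^{m_0+1}$ agrees modulo $t^2$ with an exact convergent solution. Apply this to $\di w=0$ and use (i) and (ii). \qed

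\medskip
The quartic term $w_4$ of $w$ can be computed without fixing a gauge.

\begin{lema}\label{quartic}
Let $\psi_t\in\E$ be a curve through $\psi$ with $\dot\psi_0=\alpha\in\F$ and $\di W_{\psi_t}=O(t^3)$. Then $W(\psi_t)=W(\psi)+w_4(\alpha)t^4+O(t^5)$. If $\alpha$ is unobstructed to third order, then $w_4(\alpha)=0$.
\end{lema}
\begin{proof}
We have $\K(\alpha)=0$, so $\di W_{\psi_{t\alpha}}=O(t^3)$ as well. Write $\psi_t-\psi_{t\alpha}=t^2\chi+O(t^3)$. Comparing the differentials of $W$ along the two curves gives $H(\chi,\cdot)=0$. Hence
$$W(\psi_t)-W(\psi_{t\alpha})=\tfrac12t^4H(\chi,\chi)+O(t^5)=O(t^5),$$
which is the first claim. If $\di W_{\psi_t}=O(t^4)$, then $W(\psi_t)=W(\psi)+O(t^5)$.
\end{proof}

\section{Third order obstructions}
\subsection{Circle bundles over Fano threefolds}
Let $(Z,\omega)$ be a K\"ahler-Einstein Fano threefold with Einstein constant $8$. The circle bundle $\widetilde M$ of $K_Z$ carries a multiple $\eta$ of the connection form, with Reeb field $\xi$ of period $\pi/2$, and the tautological $(3,0)$-form $\Omega$. We choose the radius so that $(\omega,\Omega)$ is an $\mathrm{SU}(3)$-structure on $\ker\eta$. Then $\di\eta=2\omega$ and $\di\Omega=4i\eta\w\Omega$, so
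$$\varphi=\eta\w\omega+\re\Omega,\qquad\psi=\tfrac12\omega^2-\eta\w\im\Omega$$
is nearly $G_2$.

Let $\mathcal G$ be the group of holomorphic and antiholomorphic isometries of $Z$. It acts naturally on $\widetilde M$. Antiholomorphic elements send $(\eta,\Omega)$ to $(-\eta,\overline\Omega)$, so $\mathcal G$ preserves $\varphi$. Let $\Gamma\subset\mathcal G$ be a finite subgroup acting freely on $\widetilde M$, and put $M=\widetilde M/\Gamma$.

\begin{lema}\label{proper}
If $\Gamma$ contains an antiholomorphic element, then $(M,\varphi)$ is proper.
\end{lema}
\begin{proof}
Killing spinors on $\widetilde M$ correspond to parallel sections of $\Lambda^{0,0}\oplus\Lambda^{0,2}\oplus\Lambda^{0,4}$ on the Calabi-Yau cone. A parallel $(0,2)$-form $\beta$ satisfies $\li_\xi\beta=-2i\beta$, so it vanishes because $\xi$ has period $\pi/2$. Hence the Killing spinors form a plane, and they induce the forms $\eta\w\omega+\re(e^{i\theta}\Omega)$. An antiholomorphic element replaces $\theta$ by $-\theta$, so it fixes only a line in that plane.
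\end{proof}

Let $\Hh\cong H^1(Z,TZ)$ be the space of harmonic Beltrami forms. Let $\Pp=\ker(\Delta-16)\subset C^\infty(Z)$ be the space of Killing potentials, and $\Pi$ the $L^2$-projection onto it. For $\mu\in\Hh$ put $\alpha_\mu=-\eta\w\im(\mu\lrcorner\Omega)$ and $|\mu|^2=\mathrm{tr}(\mu\bar\mu)$.

\begin{teo}\label{fano}
The map $\mu\mapsto\alpha_\mu$ embeds $\Hh^\Gamma$ in $\K^{-1}(0)\subset\F$, and
$$w_4(\alpha_\mu)=-\tfrac15\int_M\big(\Pi|\mu|^2\big)^2\vol .$$
The following are equivalent: $\alpha_\mu$ is integrable; $\alpha_\mu$ is unobstructed to third order; $\Pi|\mu|^2=0$.
\end{teo}

The proof needs some preparation. Call a pair $(\eta',\Omega')$ near $(\eta,\Omega)$ \emph{admissible} if $\eta'-\eta$ is basic, $\Omega'$ is horizontal and decomposable, and $\di\Omega'=4i\eta'\w\Omega'$. Then $\omega'=\frac12\di\eta'$ satisfies $\omega'\w\Omega'=0$. So $(\omega',e^{-a}\Omega')$ is an $\mathrm{SU}(3)$-structure for a unique basic function $a$. Put
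$$v'=\tfrac16\eta'\w\omega'^3,\qquad\beta'=\tfrac14(\eta'\w\omega'+\re\Omega'),\qquad\psi'=\di\beta'=\tfrac12\omega'^2-\eta'\w\im\Omega'.$$
Writing $\psi'=\frac12\omega'^2-(e^a\eta')\w\im(e^{-a}\Omega')$ we read off
$$\varphi(\psi')=e^a\eta'\w\omega'+e^{-a}\re\Omega',\qquad\vol(\psi')=e^av'.$$
Moreover $4\beta'\w\psi'=(3+4e^{2a})v'$, and $\int v'$ does not depend on the pair. For $\Gamma$-invariant pairs it follows that
\begin{equation}\label{test}
\begin{split}
W(\psi')&=W(\psi)-2\int_M(e^a-1)^2v',\\
\varphi(\psi')-4\beta'&=(e^a-1)\eta'\w\omega'+(e^{-a}-1)\re\Omega'.
\end{split}
\end{equation}

\begin{lema}\label{family}
There is a smooth $\mathcal G$-equivariant family of admissible pairs, for $y\in\Hh$ near $0$, with
$$\eta_y=\eta+O(|y|^2),\qquad\Omega_y=\Omega+y\lrcorner\Omega+O(|y|^2),\qquad a(y)\in\Pp,$$
and $a(y)=-\frac12\Pi|y|^2+O(|y|^3)$.
\end{lema}
\begin{proof}
Since $H^2(Z,TZ)=0$, the Kuranishi family $\mu(y)=y+O(|y|^2)$ consists of integrable Beltrami forms. It is equivariant by uniqueness. By \cite[Theorem 2.2]{CSYZ} it satisfies $\mathrm{div}\,\mu(y)=0$ and $\mu(y)\lrcorner\omega=0$.

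Let $\Omega'=\exp(\mu(y))\lrcorner\Omega$. Integrability gives $\di\Omega'=(4i\eta+\theta)\w\Omega'$ for a basic form $\theta$, which we can take of type $(0,1)$ on $Z$. The $(3,1)$-component of this equation shows that $\theta=\pm\mathrm{div}\,\mu(y)=0$. So $(\eta,\Omega')$ is admissible, with $e^{2a}=\det(1-\mu(y)\overline{\mu(y)})$. Thus $a=-\frac12|y|^2+O(|y|^3)$.

For a small function $\kappa$ on $Z$ the pair $(\eta+i(\partial_y-\bar\partial_y)\kappa,\ e^{4\kappa}\Omega')$ is again admissible. At $y=0$ and $\kappa=0$, the derivative of $a$ in the direction $\kappa$ is $-\frac14(\Delta-16)\kappa$. By the implicit function theorem and elliptic regularity there is a unique small $\kappa(y)\perp\Pp$ for which $a\in\Pp$. It satisfies $\kappa(y)=O(|y|^2)$, and the claim follows.
\end{proof}

\begin{lema}\label{solve}
Let $\nu=\eta\w\omega-\re\Omega$ and $f\in\Pp$. Then $\gamma=f\eta\w\omega$ satisfies $\widehat{\di\gamma}-4\gamma\equiv-5f\nu$.
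\end{lema}
\begin{proof}
We have $\di\gamma=\frac12\di f\w\varphi+\frac12\di f\w\nu+2f\omega^2$. For horizontal $X,Y$,
$$\la X\w\eta\w\omega,Y\w\eta\w\omega\ra=\la X\w\re\Omega,Y\w\re\Omega\ra=2\la X,Y\ra,$$
which implies $\di f\w\nu\in\Omega^4_{27}$. The form $\frac12\omega^2$ has component $\frac37\psi$ in $\Lambda^4_1$ and no component in $\Lambda^4_7$. So \eqref{hat} gives
$$\widehat{\di\gamma}=\star(\di f\w\re\Omega)+f(3\varphi-4\eta\w\omega)=-\eta\w(\nabla f\lrcorner\im\Omega)+f(3\re\Omega-\eta\w\omega).$$
Since $\nabla f$ is holomorphic on $Z$, we have $\li_{\nabla f}\Omega=-\frac12(\Delta f)\Omega=-8f\Omega$. Cartan's formula then yields
$$\di(\nabla f\lrcorner\re\Omega)=-8f\re\Omega-4\eta\w(\nabla f\lrcorner\im\Omega).$$
Hence $-\eta\w(\nabla f\lrcorner\im\Omega)\equiv2f\re\Omega$, and the claim follows.
\end{proof}

Next let $V$ be the natural lift of a Killing field of $Z$, and suppose $\di\rho=4i\eta'\w\rho$ for a complex $3$-form $\rho$. Then $\bar\rho\w\eta'$ is closed, so Cartan's formula gives
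\begin{equation}\label{mom}
\int_{\widetilde M}\li_V\rho\w\bar\rho\w\eta'=4i\int_{\widetilde M}\eta'(V)\,\rho\w\bar\rho\w\eta'.
\end{equation}
Taking $\rho=\Omega$ shows that $h_V=\eta(V)$ has mean zero. By Matsushima's theorem, $V\mapsto h_V$ therefore identifies the Killing fields with $\Pp$. Taking $\rho=y\lrcorner\Omega$ with $y\in\Hh$ we recover the identity
\begin{equation}\label{mom2}
\int_Z\la\li_Vy,y\ra=4i\int_Zh_V|y|^2,
\end{equation}
which can also be found in \cite{CSYZ}.

\begin{proof}[Proof of Theorem \ref{fano}]
Let $\psi'_t$ be the form associated with the pair of Lemma \ref{family} at $y=t\mu$, and put $f=-\frac12\Pi|\mu|^2$. By \eqref{dW} and \eqref{test},
$$\di W_{\psi'_t}=t^2\int_Mf\nu\w(\cdot)+O(t^3),\qquad W(\psi'_t)=W(\psi)-2t^4\int_Mf^2\vol+O(t^5).$$
So the tangent vector $\alpha_\mu$ lies in $\ker H$. It has type $27$, because $\mu\lrcorner\Omega$ is primitive of type $(2,1)$. Hence $\alpha_\mu\in\F$, and clearly $\alpha_\mu$ determines $\mu$.

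By Lemma \ref{solve}, the form $\chi=-\frac15\di(f\eta\w\omega)$ satisfies $H(\chi,\cdot)=\int_Mf\nu\w(\cdot)$. Thus $\di W=O(t^3)$ along $\psi'_t-t^2\chi$, and $\K(\alpha_\mu)=0$. We have $f\nu\w\chi=-\frac{12}5f^2\vol$, so Lemma \ref{quartic} gives
$$w_4(\alpha_\mu)=-2\int_Mf^2\vol-\tfrac12\int_Mf\nu\w\chi=-\tfrac45\int_Mf^2\vol .$$
This is the stated formula. By the same lemma, $\Pi|\mu|^2=0$ whenever $\alpha_\mu$ is unobstructed to third order.

Conversely assume $\Pi|\mu|^2=0$. Let $\mathcal G_\mu\supset\Gamma$ be the stabiliser of $\mu$, and put $\Pp_\mu=\{h_V:\li_V\mu=0\}$. By \eqref{mom2}, the derivative of $y\mapsto\Pi|y|^2$ at $\mu$ has image $\Pp_\mu^\perp\subset\Pp$. By averaging, it also maps the $\mathcal G_\mu$-fixed part of $\Hh$ onto that of $\Pp_\mu^\perp$. Apply the implicit function theorem to the $\Pp_\mu^\perp$-component of the smooth map $(t,y)\mapsto t^{-2}a(ty)$. We obtain a smooth curve $y_t$, fixed by $\mathcal G_\mu$, with $y_0=\mu$ and $a(ty_t)\in\Pp_\mu$.

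Fix a small $t$ and write $a(ty_t)=h_V$. The field $V$ preserves the pair $(\eta',\Omega')$ at $ty_t$, so \eqref{mom} gives $\int\eta'(V)e^{2h_V}v'=0$. By Stokes' theorem, $\int\eta'(V)v'$ is the same for all $V$-invariant $\eta'$, so it vanishes too. Subtracting,
$$0=\int\eta'(V)(e^{2h_V}-1)v'=(2+o(1))\int h_V^2\vol\qquad\text{as }t\to0 .$$
Hence $a(ty_t)=0$. By \eqref{test} these pairs give a curve of nearly $G_2$ structures on $M$ tangent to $\alpha_\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{examples}}
(i) Let $Z$ be the blow-up of the quadric
$$\mathcal Q=\{z_0^2+z_1z_2+z_3z_4=0\}\subset\mathbb{CP}^4$$
along the disjoint conics $C_1=\{z_1=z_2=0\}$ and $C_2=\{z_3=z_4=0\}$. This Fano threefold is K\"ahler-Einstein by \cite[Proposition 6.3]{Su}. The torus $T^2$ acts on it, with weights $(1,0),(-1,0),(0,1),(0,-1)$ on $z_1,\dots,z_4$. So does the antiholomorphic map
$$\iota[z_0:z_1:z_2:z_3:z_4]=[\bar z_0:\bar z_4:\bar z_3:-\bar z_2:-\bar z_1],$$
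which exchanges the conics. Conjugation by $\iota$ exchanges the factors of $T^2$, and $\iota^2=(-1,-1)\in T^2$.

By the Bando-Mabuchi theorem \cite{BM}, the K\"ahler-Einstein metrics form a symmetric space of non-positive curvature. So one of them is invariant under the compact group generated by $T^2$ and $\iota$, and we use that one.

On $\mathcal Q$, the involution $\iota^2$ is the reflection in $\{z_0=0\}$, which meets both conics transversally. Its fixed locus on $Z$ is therefore a smooth divisor, along which it acts on $K_Z$ by $-1$. Hence $\Gamma=\la\iota\ra\cong\mathbb Z_4$ acts freely on $\widetilde M$, and $M$ is proper by Lemma \ref{proper}.

Let $\mathcal N_i$ be the normal bundle of $C_i$ in $\mathcal Q$. Consider the exact sequence
$$H^0(\mathcal Q,T\mathcal Q)\to H^0(C_1,\mathcal N_1)\oplus H^0(C_2,\mathcal N_2)\to H^1(Z,TZ).$$
The weight $(1,-1)$ occurs once in $H^0(\mathcal Q,T\mathcal Q)=\mathfrak{so}(5,\mathbb C)$ and once in each $H^0(C_i,\mathcal N_i)$. So it occurs in $\Hh$. The antilinear map $\iota$ sends the weight $(p,q)$ to $(-q,-p)$, and $\iota^2$ acts by $(-1)^{p+q}$. Thus $\iota$ is an antilinear involution of the $(1,-1)$ weight space, and it fixes some $\mu\ne0$ there.

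Choose $V$ with $\li_V\mu=i\mu$. Then \eqref{mom2} gives $\Pi|\mu|^2\ne0$. By Theorem \ref{fano}, $\alpha_\mu\in\K^{-1}(0)$ is obstructed to third order.

\medskip
(ii) Let $Z\subset\mathbb{CP}^4$ be the Fermat quartic, which is K\"ahler-Einstein by \cite{Ti}. Its automorphism group is finite, so $\Pp=0$ and the metric is unique. Complex conjugation is thus an isometry, and it has no fixed points. Let $\Gamma$ be the group it generates. Then $\dim_\R\Hh^\Gamma=h^1(Z,TZ)=45$.

Since $\Pp=0$, all the pairs of Lemma \ref{family} have $a=0$. They give a family of nearly $G_2$ structures on $M$ parametrised by a ball in $\Hh^\Gamma$, all proper by Lemma \ref{proper}. The derivative $\mu\mapsto\alpha_\mu$ of the family is injective. So Lemma \ref{slice}(ii) embeds a smaller ball in the critical set of $w$.

A Killing field of $\widetilde M$ preserves the plane of Killing spinors, hence also $\xi$. It therefore projects to $Z$, and so is a multiple of $\xi$. As $\xi$ does not descend to $M$, the group $\Aut(M,\varphi)$ is finite. The claim follows from Theorem \ref{main}(i). \qed

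\section{Einstein deformations}
We use real spinors, with $X\cdot X=-|X|^2$, and sum over repeated indices. The structure $\varphi$ is given by a unit spinor $\sigma$ with $\nabla_X\sigma=\frac12X\cdot\sigma$. Every spinor is uniquely of the form $c\sigma+Y\cdot\sigma$, and
$$X\cdot Y\cdot\sigma=-\la X,Y\ra\sigma+(X\times Y)\cdot\sigma$$
defines the cross product. Let $D$ be the Dirac operator. For a spinor valued $1$-form $\rho$ put
$$\gamma\rho=e_j\cdot\rho(e_j),\qquad\Dd\rho=e_j\cdot\nabla_j\rho .$$
The use of such forms in deformation theory goes back to M.~Wang \cite{Wa}. The next lemma is a form of the well-known relation between the twistor and Rarita-Schwinger operators of an Einstein metric, see \cite{HoS}.

\begin{lema}\label{RS}
Let $g'$ be a metric on $M$ with $\Ric=6g'$, and let $D\sigma'=(\varepsilon-\frac72)\sigma'$. Then $\rho(X)=\nabla_X\sigma'-\frac12X\cdot\sigma'$ satisfies
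$$\gamma\rho=\varepsilon\sigma',\qquad\big((\Dd+\tfrac52)\rho\big)(X)=\varepsilon\big(\rho(X)+X\cdot\sigma'\big),\qquad\|\rho\|^2=\varepsilon(\varepsilon-6)\|\sigma'\|^2 .$$
\end{lema}
\begin{proof}
The first identity is clear, and the third follows from $D^2=\nabla^*\nabla+\frac{21}2$. The curvature of $\nabla^+_X=\nabla_X-\frac12X\cdot$ satisfies $e_j\cdot R^+(e_j,X)=\frac12\Ric(X)\cdot-\,3X\cdot=0$. Hence
$$e_j\cdot(\nabla^+_j\rho)(X)=e_j\cdot(\nabla^+_X\rho)(e_j).$$
The left side is $(\Dd\rho+\frac72\rho)(X)$. The right side is $\nabla_X(\gamma\rho)+\frac12X\cdot\gamma\rho+\rho(X)$. This gives the second identity.
\end{proof}

\begin{lema}\label{van}
Assume the hypotheses of Theorem \ref{einstein}. If $\gamma\rho=0$, $\Dd\rho=-\frac52\rho$ and the $1$-form $\la\rho,\sigma\ra$ is exact, then $\rho=0$.
\end{lema}
\begin{proof}
From $\gamma\Dd\rho=-D\gamma\rho-2(\nabla_j\rho)(e_j)$ we get $(\nabla_j\rho)(e_j)=0$. Together with $\gamma\rho=0$ this shows that $\la\rho,\sigma\ra$ is coclosed, hence zero. So $\rho=\rho_A$, where $\rho_A(X)=A(X)\cdot\sigma$ for a field of endomorphisms $A$. Split $A=h+\beta$ into its symmetric and skew parts. The condition $\gamma\rho=0$ says that $\mathrm{tr}\,h=0$ and $\beta\in\mathfrak g_2$.

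Put $(\curl A)X=e_j\times(\nabla_jA)X$ and $(\delta A)X=-\la(\nabla_jA)X,e_j\ra$. Since $e_j\cdot Y\cdot e_j=5Y$,
\begin{equation}\label{DA}
\Dd\rho_A=\rho_{\curl A}+\tfrac52\rho_A+\delta A\otimes\sigma .
\end{equation}
Hence $\curl A=-5A$ and $\delta A=0$. Also $(\nabla_j\rho)(e_j)=0$ gives $(\nabla_jA)e_j=0$. Therefore $\delta h=\delta\beta=0$.

We now apply the Weitzenb\"ock formula for $\Dd^2$. Let $\mathcal W$ be the Weyl tensor and put $(\mathring{\mathcal W}A)X=\mathcal W(X,e_l)Ae_l$. The curvature term of the twisting bundle is $-\frac12e_j\cdot e_k\cdot\rho(R(e_j,e_k)X)$. Its constant curvature part equals $\rho(X)$, because $\gamma\rho=0$. Its Weyl part equals $-2(\mathring{\mathcal W}A)X\cdot\sigma$, because the $2$-forms $\mathcal W(X,Y)$ annihilate $\sigma$. Using $\delta A=0$ and \eqref{DA} we also find
$$\nabla^*\nabla\rho=\rho_{\nabla^*\nabla A}+\Dd\rho-\tfrac34\rho .$$
Adding these terms and $\frac{21}2\rho$ gives
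$$0=(\Dd-\tfrac72)(\Dd+\tfrac52)\rho=\rho_{LA},\qquad L=\nabla^*\nabla-2\mathring{\mathcal W}+2 .$$
The operator $L$ commutes with transposition, so $Lh=0$. On trace free symmetric tensors $L$ is the Einstein operator $\nabla^*\nabla-2\mathring R$. Thus $h$ is an essential infinitesimal Einstein deformation.

By hypothesis $h$ comes from $\F$, so $(1+th)^*\varphi$ solves \eqref{str} to first order. Identify the spinor bundles of these metrics as in \cite{BG}. Then the defining spinor is constant in $t$, Clifford multiplication by $X$ varies by $h(X)\cdot$, and $\nabla_X\sigma$ varies by
$$\tfrac12\sum_{j\ne k}(\nabla_jh)(X,e_k)\,e_j\cdot e_k\cdot\sigma=\tfrac12(\curl h)X\cdot\sigma .$$
The linearised Killing spinor equation is therefore $\curl h=h$, that is $\Dd\rho_h=\frac72\rho_h$. As $\Dd$ is self-adjoint, $0=(\rho_h,\rho)=\|h\|^2$.

It remains to treat $A=\beta$. Let $\phi_{jlm}=\la e_j\times e_l,e_m\ra$, so that $\phi=\pm\varphi$ and $\nabla\phi=\pm\psi$. The matrix of $\curl\beta$ is $c_{km}=\phi_{jlm}\nabla_j\beta_{kl}$. Since $\beta\in\mathfrak g_2$,
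$$\beta_{kl}\phi_{ljm}+\beta_{jl}\phi_{klm}+\beta_{ml}\phi_{kjl}=0 .$$
Apply $\nabla_j$ and use $\delta\beta=0$. This gives $c_{km}-c_{mk}=\beta_{jl}\nabla_j\phi_{klm}=\pm2\beta_{km}$. On the other hand $c=-5\beta$. Hence $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{einstein}]
Let $g_n\to g$ be Einstein metrics, scaled so that $\Ric=6g_n$. By Lemma \ref{RS} and properness, $-\frac72$ is a simple eigenvalue of $D$. So $g_n$ has an eigenspinor $\sigma_n\to\sigma$ with eigenvalue $\varepsilon_n-\frac72$, where $\varepsilon_n\to0$. Let $\rho_n$ be the associated $1$-forms. If $\rho_n=0$, then $\sigma_n$ is a Killing spinor and defines the required structure.

Suppose instead that $\rho_n\ne0$ along a subsequence. By Lemma \ref{RS} we have $\varepsilon_n=O(\|\rho_n\|^2)$. So for $\hat\rho_n=\rho_n/\|\rho_n\|$, both $\gamma\hat\rho_n$ and $(\Dd+\frac52)\hat\rho_n$ tend to zero in $L^2$. By ellipticity a subsequence converges, in $L^2$ and weakly in $H^1$, to some $\rho\ne0$ with $\gamma\rho=0$ and $\Dd\rho=-\frac52\rho$. The forms $\la\rho_n,\sigma_n\ra=\frac12\di|\sigma_n|^2$ are exact, hence so is $\la\rho,\sigma\ra$. This contradicts Lemma \ref{van}.

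Squashed $3$-Sasaki structures are proper, and they satisfy the hypothesis by \cite[Theorem 1.1(i)]{NS2}. On $N(1,1)$ we have $\K^{-1}(0)=\{0\}$ by \cite{NS1}, so its Einstein rigidity follows from Theorem \ref{main}(iii).
\end{proof}

\section{The Aloff-Wallach space $N(1,1)$ and its neighbours}
In this section we prove Theorem \ref{esch}. Let $M=N(1,1)$ with its squashed structure $\varphi$. We use the following known facts.
\begin{itemize}
\item[$\bullet$] We have $b_3(M)=0$ \cite{GS}. The Killing fields form the algebra $\mathfrak{su}(3)\oplus\mathfrak{so}(3)$, by the description of isometries of normal homogeneous spaces in \cite{Re}.
\item[$\bullet$] $\F\cong\mathfrak{su}(3)$ as an $\mathrm{SU}(3)$-module, with trivial $\mathrm{SO}(3)$-action \cite{AS}.
\item[$\bullet$] The cubic $\K(x)x$ is a non-zero multiple of $i\det x$ \cite{NS1}.
\end{itemize}

\subsection{The transverse equation}
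The torus $T$ with Lie algebra $\mathfrak t\oplus\mathfrak t$ acts on $\mathrm{SU}(3)$ and on $(M,\varphi)$. Fix a $T$-invariant connection form $\theta$ on $\mathrm{SU}(3)\to M$ with $\theta(\zeta_0)=1$. For any $\zeta$ near $\zeta_0$, rational or not, let $V$ be the induced vector field on $M$ and put $b=\theta(\zeta)$. The map
$$\beta\mapsto\beta-b^{-1}\theta\w(V\lrcorner\beta)$$
is an algebra isomorphism from $T$-invariant forms on $M$ to $T$-invariant forms on $\mathrm{SU}(3)$ which are basic for $\zeta$. Its inverse is restriction to $\ker\theta$. Under this isomorphism the exterior derivative becomes
$$\di_\zeta\beta=\di\beta-b^{-1}\di\theta\w(V\lrcorner\beta).$$
Since $\di b=-V\lrcorner\di\theta$, we have $\int_Mb^{-1}\di_\zeta\gamma=0$ for all $6$-forms $\gamma$.

For small $u\in S$ put
$$\beta'=\tfrac14\varphi+\di^{-1}u,\qquad\psi'=\di_\zeta\beta',\qquad\Theta=\varphi(\psi')-4\beta'.$$
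We look for a $T$-invariant $u$ with $\di_\zeta\Theta=0$. When $E_\zeta$ is defined, $\varphi(\psi')$ then descends to a nearly $G_2$ structure on it.

The operator $b^{-1}\di_\zeta\di^{-1}$ has order $0$. Transposing it, we can write
\begin{equation}\label{par}
\int_Mb^{-1}\Theta\w\di_\zeta\di^{-1}\chi=H(u,\chi)+\int_MN_\zeta(u)\w\chi\qquad\text{for }\chi\in\E .
\end{equation}
Here $N_\zeta$ is $T$-equivariant and smooth in $\zeta$, it is built from operators of order $0$ and fibrewise analytic maps, and $N_{\zeta_0}\equiv N$. As in Section \ref{red}, the equation $u=x-GN_\zeta(u)$ has a unique small solution $u_\zeta(x)$. By the proof of Lemma \ref{reg} it is smooth in $(\zeta,x)$ with values in every $H^l$. It is $T$-invariant when $x\in\F^T$. The right side of \eqref{par} then vanishes for $\chi\in S'$, and on $\F$ it defines a map
$$\K_\zeta:\F^T\to(\F^T)^*$$
near $0$, depending continuously on $\zeta$. By \eqref{dw} we have $\K_{\zeta_0}=\di w$.

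The space $\F^T$ is a Cartan subalgebra of $\mathfrak{su}(3)$. In a suitable complex coordinate $z$ on it, the cubic term of $w$ is a non-zero multiple of $\re z^3$. Hence $\K_{\zeta_0}$ has degree $-2$ on every small circle around $0$. It follows that for $\zeta$ near $\zeta_0$ the map $\K_\zeta$ has a zero $x(\zeta)$, with $x(\zeta)\to0$ as $\zeta\to\zeta_0$.

We claim that $\di_\zeta\Theta=0$ for $u=u_\zeta(x(\zeta))$. The linear form
$$\gamma\mapsto\int_Mb^{-1}\di_\zeta\Theta\w\gamma=\int_Mb^{-1}\Theta\w\di_\zeta\gamma$$
on invariant $3$-forms vanishes on the following three subspaces.
\begin{itemize}
\item[$\bullet$] The forms $\di^{-1}\chi$ with $\chi\in S^T$, by construction.
\item[$\bullet$] The forms $\di_\zeta\tau$ with $\tau$ an invariant $2$-form, because $\di_\zeta^2=0$.
\item[$\bullet$] The forms $Y\lrcorner\psi'$ with $Y$ an invariant vector field. Indeed, the flow of the horizontal lift of $Y$ commutes with $T$, so it preserves the functional $\int_Mb^{-1}(4\vol(\psi')-2\beta'\w\psi')$. The derivative of this functional along the flow is the value of our linear form on $Y\lrcorner\psi'$.
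\end{itemize}
Consider the map $(\chi,\tau,Y)\mapsto\di^{-1}\chi+\di_\zeta\tau+Y\lrcorner\psi'$, from invariant triples of class $H^{k-1}\times H^{k+1}\times H^k$ to invariant $3$-forms of class $H^k$. For $\zeta=\zeta_0$ and $u=0$ it is onto, by Proposition \ref{split} and $b_3(M)=0$. Surjectivity is an open condition, so the claim follows.

\subsection{Holonomy, symmetries and topology}
As $\zeta\to\zeta_0$, the transverse metrics converge smoothly to $g$ on local transversals. The cone over $M$ is real analytic with holonomy $\mathrm{Spin}(7)$. So finitely many covariant derivatives of its curvature at one point span an algebra of dimension $21$. This condition is open, hence the cone over $E_\zeta$ also has holonomy $\mathrm{Spin}(7)$.

Now let $\zeta_n\to\zeta_0$, and let $Y_n$ be a complex Killing field on $E_{\zeta_n}$ of $T$-weight $\lambda_n$. Then $\lambda_n(\zeta_n)=0$. Lift $Y_n$ to a section of $\ker\theta$ and normalise it in $L^2$. The second derivatives of a Killing field are determined by the field and the curvature, and the lift is $\zeta_n$-invariant. So the lifts are bounded in every $C^l$. A subsequence converges to a non-zero Killing field of $M$, and the bounded weights $\lambda_n$ are eventually constant along it.

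Thus for $\zeta$ near $\zeta_0$, every weight that occurs is zero or one of the roots $k_i-k_j$, $\pm(l_1-l_2)$ of $\mathfrak{su}(3)\oplus\mathfrak{so}(3)$. The same argument, applied to orthonormal families, shows that the zero weight space has dimension at most $3$. If no root vanishes on $\zeta$, the Killing algebra of $E_\zeta$ is therefore $(\mathfrak t\oplus\mathfrak t)/\R\zeta$. In particular it neither acts transitively nor contains $\mathfrak{su}(2)$.

Finally take $k=(-1,0,1)$ and $l=(n,n+6,-2n-6)$ with $n\equiv2\bmod70$. The action is free provided $\gcd(l_1-k_i,l_2-k_j)=1$ for all $i\ne j$. These six numbers are
$$\gcd(n,5),\ \ \gcd(n,7),\ \ \gcd(n-1,7),\ \ \gcd(n-1,8),\ \ \gcd(n+1,4),\ \ \gcd(n+1,5),$$
and all of them equal $1$. The generator $\zeta=(k,l)/n$ tends to $\zeta_0$, and no root vanishes on it. By \cite{Es}, the order of $H^4(E_\zeta,\mathbb Z)$ is the absolute value of the difference of the second elementary symmetric functions of $k$ and $l$, which here is $3n^2+18n+35$. So infinitely many homotopy types occur. This proves Theorem \ref{esch}. \qed

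\end{document}
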